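\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator*{\osc}{osc}
\def\R{{\mathbb R}}
\def\0{{\mathbf 0}}
\def\we{{\mathbf w}}
\def\ve{{\mathbf v}}
\def\ce{{\mathbf c}}
\def\ke{{\mathbf k}}
\def\n{{\mathbf n}}
\def\eo{{\mathbf e}_1}
\def\e{\varepsilon}
\def\om{\omega}
\newenvironment{proofof}[1]{\begin{proof}[\indent\underline{\sc Proof of #1}]}{\end{proof}}

\begin{document}
\title{A Basic Vorticity Estimate for the Plane Steady Navier--Stokes Equations and Amick's Conjecture for Small Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
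\maketitle

\begin{abstract}
We prove that a plane steady Navier--Stokes flow which adheres to an obstacle and is slow on one annulus around it either vanishes identically, or has a finite Dirichlet integral and a \emph{nonzero} limit at infinity. No symmetry is assumed, and a priori the velocity may grow like $|z|^\alpha$ with $\alpha<1/3$. This establishes Amick's Liouville conjecture for small solutions, and shows that the Finn--Smith flows are the only nontrivial small solutions. The main tool holds for all Reynolds numbers: the weak $L^3$-norm of the vorticity outside a closed curve is controlled by data on that curve alone.
\end{abstract}

\section{Introduction}

This paper deals with the steady Navier--Stokes system
\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{aligned}
&-\Delta\we+(\we\cdot\nabla)\we+\nabla p=\0\ \ \text{in }\Omega,\\
&\nabla\cdot\we=0\ \ \text{in }\Omega
\end{aligned}
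\right.
\end{equation}
for the velocity $\we=(w_1,w_2)$ and the pressure $p$. Unless stated otherwise, $\Omega=\R^2\setminus\overline U$ is a connected exterior domain. The obstacle $U$ is a nonempty bounded open set with smooth boundary, possibly with several components. The system is invariant under $\we(z)\mapsto r\we(rz)$, so we assume that $\overline U$ lies in the unit disk $B_1$. All solutions are smooth. As usual, $\we$ is called a \emph{$D$-solution} if $\int_\Omega|\nabla\we|^2<\infty$.

The central question of the subject goes back to Leray \cite{L33}. It is the \emph{flow around an obstacle problem}: solve \eqref{NS} with
\begin{equation}\tag{OBS}\label{OBS}
\we|_{\partial\Omega}=\0,\qquad \we(z)\to\we_\infty\ \ \text{as }|z|\to\infty
\end{equation}
(see \cite{Yud03} and the survey \cite{KR23}). The work of Gilbarg and Weinberger \cite{GW78} and of Amick \cite{A88} led to the following general fact.

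\begin{thm}[\cite{KPR19,KPR20}]\label{t:KPR}{\sl
Every $D$-solution in an exterior domain is bounded near infinity and converges uniformly to some constant vector $\we_\infty$.}
\end{thm}

When the limit is small \emph{and different from zero}, the problem is well understood. Existence is due to Finn and Smith, and uniqueness to Korobkov and Ren.

\begin{thm}[\cite{FS67,KR21}]\label{t:FS}{\sl
There is $\lambda_0=\lambda_0(\Omega)>0$ such that for $\we_\infty=\lambda\eo$ with $0<\lambda<\lambda_0$ the problem \eqref{NS}, \eqref{OBS} has exactly one $D$-solution.}
\end{thm}

The value $\lambda=0$ is missing here. It is the subject of a conjecture that goes back to \cite{A88}.

\begin{conj}[Amick]\label{conj}{\sl
If $\we$ is a $D$-solution to \eqref{NS}, \eqref{OBS} with $\we_\infty=\0$, then $\we\equiv\0$.}
\end{conj}

This conjecture is a principal obstruction to solving \eqref{OBS} at large Reynolds numbers. Leray's method yields a $D$-solution, but one does not know that its limit is nonzero (see \cite[Chapter XII]{G11}, \cite{KR23}). The usual energy argument proves the conjecture only under a decay assumption of about $o(|z|^{-1/3})$. Without it, the dissipation might be paid for by energy arriving from infinity. To our knowledge, this has not been excluded even for solutions with an arbitrarily small Dirichlet integral.

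Much of the recent progress rests on the \emph{basic velocity estimates} of \cite{GKR23,KR25}, which Korobkov and Zhuang \cite{KZ26} have refined by means of the vorticity $\om=\partial_yw_1-\partial_xw_2$. Let $\overline\we(r)$ be the mean value of $\we$ over the circle $|z|=r$, and put $\Omega_{r_1,r_2}=\{r_1<|z|<r_2\}$.

\begin{thm}[\cite{KR25,KZ26}]\label{t:basic}{\sl
Let $\we$ be a $D$-solution in a disk $B_R$ and $0\le r_1<r_2\le R$. Then
$$
|\overline\we(r_2)-\overline\we(r_1)|\le C\sqrt D,\qquad
|\overline\we(r_2)-\overline\we(r_1)|\le C\sqrt{\ln\Bigl(2+\frac D{D_\om}\Bigr)D_\om},
$$
where $D=\int_{\Omega_{r_1,r_2}}|\nabla\we|^2$, $D_\om=\int_{\Omega_{r_1,r_2}}\om^2$, and $C$ is universal. A bound by $C\sqrt{D_\om}$ alone is false.}
\end{thm}

Estimates of this kind involve the dissipation in the whole region between the two circles. In Conjecture \ref{conj} this is precisely the unknown quantity. Even if it is small, it may be large compared with the square of the velocity near the obstacle. What is needed is an estimate that works \emph{from the obstacle outwards}. We obtain such estimates under the mild growth condition
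\begin{equation}\tag{G}\label{G}
|\we(z)|=O(|z|^\alpha)\ \ \text{as }|z|\to\infty\qquad\text{for some }\alpha<\tfrac13 .
\end{equation}
By Theorem \ref{t:KPR}, every $D$-solution satisfies \eqref{G}. Our main result is the following.

\begin{thm}\label{t:main}{\sl
There are universal constants $\e_0,C>0$ with the following property. Let $\we$ be a solution to \eqref{NS} satisfying $\we|_{\partial\Omega}=\0$ and \eqref{G}, and let
$$\e:=\sup_{\Omega_{1,4}}|\we|\le\e_0 .$$
Then either $\we\equiv\0$, or $\we$ is a $D$-solution which converges uniformly to a vector $\we_\infty$ with
$$0<|\we_\infty|\le C\sqrt\e .$$}
\end{thm}

\begin{cor}\label{c:amick}{\sl
There is $\e_1=\e_1(\Omega)>0$ such that Conjecture \ref{conj} is true for all solutions with $\int_{\Omega\cap B_5}|\nabla\we|^2\le\e_1$.}
\end{cor}

Neither a finite Dirichlet integral nor a limit at infinity is assumed in Theorem \ref{t:main}, and $\e_0$ does not depend on the obstacle. Together with Theorem \ref{t:FS}, it completes the description of slow flows: \emph{apart from the state of rest, they are the Finn--Smith solutions}. It may also be seen as an exterior counterpart of the Liouville theorems in the whole plane. These are known for bounded solutions \cite{KNSS09} and under the same condition \eqref{G} \cite{BFZ13}. Some growth restriction is necessary, as the Couette flow $\e(1-|2z|^{-2})(-y,x)$ outside $B_{1/2}$ shows.

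We stress that we do not prove Conjecture \ref{conj} for large solutions, nor the solvability of \eqref{OBS} at large Reynolds numbers.

Theorem \ref{t:main} is deduced from two results of independent interest. The first says that closeness to a uniform stream on one annulus propagates all the way to infinity.

\begin{thm}\label{t:prop}{\sl
There are universal constants $\eta_0,C>0$ with the following property. Let $\we$ be a solution to \eqref{NS} in $\Omega_{1,\infty}$ with zero flux through the circles $|z|=r$. Assume \eqref{G} and
$$\eta:=\sup_{\Omega_{1,4}}|\we-\eo|\le\eta_0 .$$
Then $\we$ converges uniformly at infinity, and
$$\sup_{\Omega_{1,\infty}}|\we-\eo|\le C\eta,\qquad\int_{\Omega_{3,\infty}}|\nabla\we|^2\le C\eta^2 .$$}
\end{thm}

The second needs no smallness at all. It is a basic velocity estimate whose right-hand side contains only the vorticity, and only on the boundary.

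\begin{thm}\label{t:vort}{\sl
Let $\partial\Omega$ be connected, and let $\we$ be a solution to \eqref{NS} satisfying $\we|_{\partial\Omega}=\0$ and \eqref{G}. Put $V=\int_{\partial\Omega}|\partial_\n\om|\,ds$; this is also the total variation of $p$ along $\partial\Omega$. Then
\begin{equation}\label{e:vort}
\bigl|\{z\in\Omega:|\om(z)|>s\}\bigr|\le \frac{CV^2}{s^3},\qquad
|\we(z)-\we(z')|\le CV^{2/3}|z-z'|^{1/3}
\end{equation}
for all $s>0$ and $z,z'\in\Omega$, where $C$ is universal.}
\end{thm}

Let us outline the proofs. Let $\psi$ be the stream function, $\Phi=p+\frac12|\we|^2$ the Bernoulli pressure, and $\gamma=\Phi-\psi\om$. The maximum principle for $\Phi$ \cite{GW78}, the function $\gamma$, and its monotonicity along level lines of $\om$ \cite{A88} are classical. We use them to bound $\psi$ from above by $CV/s$ on the line $\{\om=s\}$. Green's formula then turns this into the first estimate in \eqref{e:vort}. The argument works outside an arbitrary closed curve.

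For Theorem \ref{t:prop} we apply it outside curved boxes of length $\rho$ and width $\sqrt\rho$, which follow the streamlines. Suppose that $|\om|\le\e/\rho$ outside such a box. Then, whatever happens far away, the remote vorticity changes the velocity at distance $r$ by at most $C\e^{2/3}(r/\rho)^{1/3}$. So the flow is still almost uniform on a much larger scale, and there the vorticity almost solves the heat equation in the von Mises variables $(x,\psi)$. Its mass is zero and its first moment is small, so the bound $\e/\rho$ is reproduced on the next scale. This last step is a compactness argument of the type familiar from regularity theory \cite{AL87}. Finally, Theorem \ref{t:main} follows by rescaling at the first radius where the local Reynolds number equals one. There the obstacle is almost a point, and the flow turns out to be almost a nonzero constant.

Section \ref{s:prel} collects auxiliary facts. Section \ref{s:vort} contains the vorticity estimate and the proof of Theorem \ref{t:vort}. Theorem \ref{t:prop} is proved in Section \ref{s:prop}, and Theorem \ref{t:main} with its corollary in Section \ref{s:main}.

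\section{Preliminaries}\label{s:prel}

We write $z=(x,y)$, $z^\bot=(-y,x)$, $\nabla^\bot=(-\partial_y,\partial_x)$ and $S_r=\partial B_r$. The letter $C$ stands for universal constants unless a dependence is indicated. The weak $L^3$ quasinorm is denoted by
$$[f]_E=\sup_{s>0}\ s\,\bigl|\{z\in E:|f(z)|>s\}\bigr|^{1/3},\qquad [f]=[f]_{\R^2}.$$

All fields below have zero flux, and hence a stream function: $\we=(\partial_y\psi,-\partial_x\psi)$ and $\Delta\psi=\om$. Put
$$L=\Delta-\we\cdot\nabla,\qquad L^*=\Delta+\we\cdot\nabla .$$
Since $\we\cdot\nabla\psi=0$, we have $L\psi=L^*\psi=\om$. Wherever \eqref{NS} holds,
\begin{equation}\label{e:id}
\nabla\Phi=\om\nabla\psi-\nabla^\bot\om,\qquad \nabla\gamma=-\psi\nabla\om-\nabla^\bot\om,\qquad L\om=0,\qquad L\Phi=\om^2 .
\end{equation}
In particular, along a curve with unit normal $\n$ and unit tangent $\n^\bot$,
\begin{equation}\label{e:tang}
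\partial_s\Phi=\om\,\we\cdot\n-\partial_\n\om .
\end{equation}
For a bounded piecewise smooth open set $E$ with outer normal $\n$, Green's formula reads
\begin{equation}\label{e:green}
\int_E(fL^*g-gLf)=\int_{\partial E}\bigl(f\,\partial_\n g-g\,\partial_\n f+fg\,\we\cdot\n\bigr)\,ds .
\end{equation}

The next lemma follows in the standard way from the interior estimates for the Stokes system (see \cite[Chapter IV]{G11}), applied repeatedly to $\we-\ce$.

\begin{lemma}\label{l:int}{\sl
Let $\we$ solve \eqref{NS} in a bounded domain $G$, let $\ce\in\R^2$, and let $|\we|,|\ce|\le M$. Then for $G'\Subset G$ and every $k$,
$$\|\we-\ce\|_{C^k(\overline{G'})}+\|\nabla p\|_{C^k(\overline{G'})}\le C(M,k,G,G')\,\sup_G|\we-\ce| .$$}
\end{lemma}

The exponent $\frac13$ in \eqref{G} is needed only in the following lemma. The argument is that of \cite{BFZ13}; we include it for completeness.

\begin{lemma}\label{l:zero}{\sl
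If $\we$ solves \eqref{NS} near infinity and satisfies \eqref{G}, then $\om(z)\to0$ as $|z|\to\infty$.}
\end{lemma}

\begin{proof}
We may assume $\alpha\ge0$. In this proof the constants depend on $\we$ and on an integer $k\ge1$. For large $r$ take $\zeta\in C_0^\infty(\Omega_{r/2,4r})$ with $0\le\zeta\le1$, $\zeta=1$ on $\Omega_{r,2r}$ and $|\nabla\zeta|\le C/r$. Put
$$X_0=|\Omega_{r/2,4r}|,\qquad X_k=\int(\zeta\om)^{2k},\qquad Y_k=\int\zeta^{2k+2}\om^{2k-2}|\nabla\om|^2 .$$
Testing $L\om=0$ with $\zeta^{2k+2}\om^{2k-1}$ gives $Y_k\le Cr^{\alpha-1}X_k$. Next, write one factor $\om$ in $X_k$ as $\partial_yw_1-\partial_xw_2$ and integrate by parts:
$$X_k\le Cr^\alpha\bigl(Y_k^{1/2}+r^{-1}X_k^{1/2}\bigr)X_{k-1}^{1/2}.$$
Hence $X_k\le Cr^{3\alpha-1}X_{k-1}$, and so $X_k\le Cr^{2-k(1-3\alpha)}$. For a large fixed $k$ it follows that $\om^k\to0$ in the norm of $H^1(\Omega_{r,2r})$ as $r\to\infty$. Thus each such annulus contains a circle on which $\max|\om|=o(1)$. The maximum principle between these circles finishes the proof.
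\end{proof}

Let $\ke(z)=-z^\bot/(2\pi|z|^2)$ be the Biot--Savart kernel.

\begin{lemma}\label{l:BS}{\sl
Let $\ve\in H^1_{\rm loc}(\R^2)$ be continuous and divergence-free, with $\ve=o(|z|)$ at infinity. Suppose that its vorticity is $\om'+\om''$, where $\om'$ is bounded and vanishes outside a bounded set $E$, and $[\om'']<\infty$. Then
$$|\ke*\om'|\le C\|\om'\|_{L^\infty}|E|^{1/2},$$
and $\ve''=\ve-\ke*\om'$ satisfies $|\ve''(z)-\ve''(z')|\le C[\om'']\,|z-z'|^{1/3}$.}
\end{lemma}

\begin{proof}
For fixed $|E|$, the integral $\int_E|z-\zeta|^{-1}d\zeta$ is largest when $E$ is a disk centered at $z$. This gives the first bound.

The integral of $|\om''|$ over any disk of radius $r$ is at most $C[\om'']r^{4/3}$. Let $d=|z-z'|$. Summation over dyadic annuli around $z$ and $z'$, with $|\nabla\ke(\zeta)|\le C|\zeta|^{-2}$ used for radii larger than $2d$, yields
$$\int|\ke(z-\zeta)-\ke(z'-\zeta)|\,|\om''(\zeta)|\,d\zeta\le C[\om'']\,d^{1/3}.$$
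The field $\int(\ke(z-\zeta)-\ke(-\zeta))\om''(\zeta)\,d\zeta$ has the same curl and divergence as $\ve''$. Their difference is harmonic and $o(|z|)$, hence constant.
\end{proof}

\section{The basic vorticity estimate}\label{s:vort}

\begin{lemma}\label{l:key}{\sl
Let $G$ be the exterior of a piecewise smooth Jordan curve $\Sigma$. Let $(\we,p)$ be a solution to \eqref{NS}, smooth in $\overline G$, with zero flux through $\Sigma$ and with $\om\to0$ at infinity. Put
$$m=\max_\Sigma|\om|,\qquad J=\int_\Sigma\bigl(|\partial_\n\om|+m\,|\we\cdot\n|\bigr)\,ds .$$
Then
\begin{equation}\label{e:sign}
\sup_G|\om|=m\le\osc_\Sigma\om ,
\end{equation}
\begin{equation}\label{e:key}
[\om]_G^3\le C\Bigl(J^2+m^2\int_\Sigma|\we|\,ds\Bigr).
\end{equation}}
\end{lemma}

\begin{proof}
Normalize $\psi$ to vanish at some point of $\Sigma$. Since $|\partial_s\psi|=|\we\cdot\n|$, from \eqref{e:tang} we get
\begin{equation}\label{e:onS}
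\osc_\Sigma\Phi\le J,\qquad m\max_\Sigma|\psi|\le J,\qquad\osc_\Sigma\gamma\le3J .
\end{equation}
Call $s>0$ \emph{regular} if it is a regular value of $\om$ and of its restrictions to the smooth pieces of $\Sigma$, and is not attained at a corner. By Sard's theorem almost every $s$ is regular. For such $s$ put
$$E_s=\{z\in G:\om(z)>s\},\qquad\Gamma_s=\{z\in\overline G:\om(z)=s\}.$$
These sets are bounded, and $\Gamma_s$ is a finite union of smooth curves. The reflection $y\mapsto-y$ changes the signs of both $\psi$ and $\om$, so it is enough to study the positive values of $\om$.

\medskip
{\sc Step 1}. By \eqref{e:id}, $|\partial_s\gamma|=|\nabla\om|>0$ along $\Gamma_s$. Hence $\Gamma_s$ contains no closed curves. It consists of arcs with both ends on $\Sigma$, and
\begin{equation}\label{e:gam}
\min_\Sigma\gamma\le\gamma\le\max_\Sigma\gamma\qquad\text{on }\Gamma_s .
\end{equation}
If $\om$ were positive on all of $\Sigma$, then for a regular $s<\min_\Sigma\om$ the set $\Gamma_s$ would be nonempty and disjoint from $\Sigma$. This is impossible, and in the same way $\om$ cannot be negative on all of $\Sigma$. So $\om$ vanishes somewhere on $\Sigma$. Together with the maximum principle this gives \eqref{e:sign}.

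\medskip
{\sc Step 2}. Let $0<\sigma<s<m$ be regular. The function
$$\Phi-\sigma\psi=\gamma+(\om-\sigma)\psi$$
satisfies $L(\Phi-\sigma\psi)=\om(\om-\sigma)\ge0$ in $E_\sigma$. By \eqref{e:onS} and \eqref{e:gam} it does not exceed $\max_\Sigma\gamma+J$ on $\partial E_\sigma$. The maximum principle extends this bound to $\overline{E_\sigma}\supset\Gamma_s$. Using the lower bound in \eqref{e:gam}, we find $(s-\sigma)\psi\le4J$ on $\Gamma_s$. Letting $\sigma\to0$, we obtain
\begin{equation}\label{e:psi}
\psi\le\frac{4J}s\qquad\text{on }\Gamma_s .
\end{equation}

\medskip
{\sc Step 3}. Apply \eqref{e:green} in $E_s$ with $f=\om-s$. On $\Gamma_s$ we have $f=0$ and $\partial_\n f=-|\nabla\om|$, while $0\le f\le m$ on the rest of $\partial E_s$. The choice $g=1$ gives $\int_{\Gamma_s}|\nabla\om|\,ds\le J$. The choice $g=\psi$ gives
$$\int_{E_s}(\om-s)\,\om\le\int_{\Gamma_s}\psi\,|\nabla\om|\,ds+J\max_\Sigma|\psi|+m\int_\Sigma|\we|\,ds .$$
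By \eqref{e:psi}, \eqref{e:onS} and $s<m$, the right-hand side is at most $s^{-1}\bigl(5J^2+m^2\int_\Sigma|\we|\,ds\bigr)$. The left-hand side is at least $2s^2|\{\om>2s\}|$. Regular values are dense, and $E_s$ is empty for $s\ge m$, so \eqref{e:key} follows.
\end{proof}

\begin{proofof}{Theorem \ref{t:vort}}
By Lemma \ref{l:zero} we may apply Lemma \ref{l:key} with $\Sigma=\partial\Omega$. Here $\we=\0$ on $\Sigma$, so $J=V$, and $V=\int_\Sigma|\partial_sp|\,ds$ by \eqref{e:tang}. Thus $[\om]_\Omega^3\le CV^2$. Now extend $\we$ by zero to $U$ and use Lemma \ref{l:BS} with $\om'=0$.
\end{proofof}

We shall use Lemma \ref{l:key} first in the following form.

\begin{lemma}\label{l:ext}{\sl
Let $\we$ be a solution in $\Omega_{1,\infty}$ with zero flux, satisfying \eqref{G}. Let $|\ce|\le1$ and $\eta=\sup_{\Omega_{1,4}}|\we-\ce|\le1$. Then there is a smooth divergence-free field $\tilde\we$ on $\R^2$, equal to $\ce$ in $B_2$ and to $\we$ outside $B_3$, such that
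\begin{equation}\label{e:ext}
|\tilde\om|\le C\eta,\qquad|\tilde\we(z)-\ce|\le C\eta^{2/3}|z|^{1/3}\qquad\text{in }\R^2 .
\end{equation}
Moreover, $q=\Delta\tilde\om-\tilde\we\cdot\nabla\tilde\om$ vanishes outside $B_3$, and
\begin{equation}\label{e:q}
|q|\le C\eta,\qquad\int_{\R^2}q=0 .
\end{equation}}
\end{lemma}

\begin{proof}
Let $\psi_\ce$ be the linear stream function of $\ce$. By Lemma \ref{l:int} we can choose the additive constant in $\psi$ so that $\|\psi-\psi_\ce\|_{C^4(\overline{\Omega_{2,3}})}\le C\eta$. Let $\tilde\we$ have the stream function $\psi_\ce+\chi\,(\psi-\psi_\ce)$, where $\chi$ is a fixed smooth function equal to $0$ in $B_2$ and to $1$ outside $B_3$.

Then $|\tilde\om|+|q|\le C\eta$ in $B_3$. By the divergence theorem and \eqref{e:tang}, $\int q=-\int_{S_3}\partial_s\Phi\,ds=0$. Lemma \ref{l:key} with $\Sigma=S_3$ gives $|\om|\le C\eta$ outside $B_3$ and $[\om]_{\Omega_{3,\infty}}\le C\eta^{2/3}$. Hence $[\tilde\om]\le C\eta^{2/3}$, and Lemma \ref{l:BS} completes the proof.
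\end{proof}

\section{Propagation of an almost uniform flow to infinity}\label{s:prop}

Throughout this section $\we$ denotes a field produced by Lemma \ref{l:ext} with $\ce=\eo$; we drop the tildes. Thus $\we(0)=\eo$, $\psi(0)=0$, the system \eqref{NS} holds outside $B_3$, and $L\om=q$ with $\int q=0$.

For $\rho\ge16$ define the \emph{boxes}
$$Q_\rho=\{(x,y):\ |x|<\rho,\ |y|<2\rho,\ |\psi|<\sqrt\rho\,\}.$$
Suppose that $|\we-\eo|\le\frac1{10}$ in $B_{3\rho}$. Then $\partial_y\psi=w_1\ge\frac9{10}$ there, and $|\psi(x,0)|\le\frac\rho{10}$ for $|x|\le\rho$. Therefore $(x,y)\mapsto(x,\psi)$ maps $\overline{Q_\rho}$ diffeomorphically onto $[-\rho,\rho]\times[-\sqrt\rho,\sqrt\rho\,]$, and smaller boxes correspond to the analogous smaller rectangles. Also
\begin{equation}\label{e:area}
\overline{B_3}\subset Q_\rho,\qquad|Q_\rho|\le5\rho^{3/2}.
\end{equation}
We shall use the rescaled variables
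$$t=\frac x\rho,\qquad\xi=\frac\psi{\sqrt\rho},\qquad dx\,dy=\frac{\rho^{3/2}}{w_1}\,dt\,d\xi ,$$
in which $Q_\rho$ is the square $(-1,1)^2$. For a function $\varphi=\varphi(t,\xi)$ one computes
\begin{equation}\label{e:chart}
\begin{aligned}
\rho\,\we\cdot\nabla\varphi&=w_1\varphi_t,\\
\rho\,\Delta\varphi&=|\we|^2\varphi_{\xi\xi}+\sqrt\rho\,\om\,\varphi_\xi-2\rho^{-1/2}w_2\,\varphi_{t\xi}+\rho^{-1}\varphi_{tt}.
\end{aligned}
\end{equation}

Assume now that, for some $\e>0$,
\begin{equation}\label{e:hyp}
|\om|\le\frac\e\rho\qquad\text{outside }Q_\rho .
\end{equation}
Let $\zeta(t,\xi)$ be a cutoff function supported outside $[-1,1]^2$, and within a box where the coordinates are defined as above. Then $|\nabla\zeta|^2+|\we\cdot\nabla\zeta|\le C(\zeta)/\rho$. Testing $L\om=0$ with $\zeta^2\om$, we obtain
\begin{equation}\label{e:cacc}
\int\zeta^2|\nabla\om|^2\,dx\,dy\le C(\zeta)\,\e^2\rho^{-3/2}.
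\end{equation}

The first lemma controls all the remote vorticity.

\begin{lemma}\label{l:tail}{\sl
If $|\we-\eo|\le\frac1{10}$ in $B_{12\rho}$ and \eqref{e:hyp} holds, then
$$[\om]_{\R^2\setminus Q_{3\rho}}\le C\e^{2/3}\rho^{-1/3}.$$}
\end{lemma}

\begin{proof}
By \eqref{e:cacc}, the integral of $|\nabla\om|^2$ over $Q_{3\rho}\setminus Q_{2\rho}$ is at most $C\e^2\rho^{-3/2}$. By Fubini's theorem in the coordinates $(x,\psi)$, there are $a\in(2\rho,3\rho)$ and $b\in(\sqrt{2\rho},\sqrt{3\rho})$ such that
$$\int_{Q_{3\rho}\cap\{|x|=a\}}|\nabla\om|^2ds\le C\e^2\rho^{-5/2},\qquad\int_{Q_{3\rho}\cap\{|\psi|=b\}}|\nabla\om|^2ds\le C\e^2\rho^{-2}.$$
Let $\Sigma$ be the boundary of $Q_{3\rho}\cap\{|x|<a,\ |\psi|<b\}$. Its two vertical sides have length at most $C\sqrt\rho$. Its other two sides are streamlines of length at most $C\rho$. Consequently
$$\int_\Sigma|\nabla\om|\,ds\le\frac{C\e}{\sqrt\rho},\qquad\int_\Sigma|\we\cdot\n|\,ds\le C\sqrt\rho,\qquad\int_\Sigma|\we|\,ds\le C\rho .$$
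Since $m\le\e/\rho$, the right-hand side of \eqref{e:key} is at most $C\e^2/\rho$.
\end{proof}

The second lemma carries \eqref{e:hyp} to the next scale with the same $\e$.

\begin{lemma}\label{l:step}{\sl
There are universal constants $K\ge100$ and $0<\delta\le\frac1{12K}$ with the following property. Suppose that $\rho\ge1/\delta$, $0<\e\le1$, that \eqref{e:hyp} holds, and that
\begin{equation}\label{e:small}
|\we-\eo|\le\delta\ \text{ in }B_{\rho/\delta},\qquad\int_{Q_\rho}\om^2+\Bigl|\int q\psi\Bigr|\le\delta\e .
\end{equation}
Then $|\om|\le\dfrac\e{K\rho}$ outside $Q_{K\rho}$.}
\end{lemma}

\begin{proof}
The value of $K$ will be fixed in Step 4, independently of the sequence below. Suppose that no $\delta$ is suitable. Then we have counterexamples $(\we_k,\rho_k,\e_k)$ with $\delta_k\to0$. We omit the index $k$ where no confusion can arise. Put
$$h_k(t,\xi)=\frac\rho\e\,\om,\qquad\mathcal O=\R^2\setminus[-1,1]^2 .$$
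The domains of $h_k$ exhaust the $(t,\xi)$-plane, and $|h_k|\le1$ in $\mathcal O$. On compact subsets of $\mathcal O$ we have, uniformly,
\begin{equation}\label{e:coef}
\we_k\to\eo,\qquad\sqrt{\rho_k}\,\om_k\to0,\qquad\rho_k\to\infty .
\end{equation}

\medskip
{\sc Step 1}. Along a subsequence, $h_k$ converges weakly-$*$ to some $h$ with $|h|\le1$ in $\mathcal O$. For $\varphi\in C_0^\infty(\mathcal O)$ we have $\int\om L^*\varphi=0$. By \eqref{e:chart} and \eqref{e:coef}, this gives $\iint h(\varphi_t+\varphi_{\xi\xi})=0$ in the limit. So $h$ is a smooth solution of $h_t=h_{\xi\xi}$ in $\mathcal O$.

Let $I\times I'\subset\mathcal O$ be a closed rectangle. By \eqref{e:cacc}, the sequence $h_k$ is bounded in $L^2(I;H^1(I'))$. Fix $\theta\in C_0^\infty(I')$ and put $H_k(t)=\int h_k\theta\,d\xi$. Insert $\varphi=a(t)\theta(\xi)$ with $a\in C_0^\infty(I)$ into the identity $\int\om\,\we\cdot\nabla\varphi=\int\nabla\om\cdot\nabla\varphi$. Using \eqref{e:cacc} again, we get
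$$\Bigl|\int_IH_k\,a'\,dt\Bigr|\le C(I,I',\theta)\bigl(\|a\|_{L^2}+\rho^{-1/2}\|a'\|_{L^2}\bigr).$$
Thus $H_k$ is the sum of a sequence bounded in $H^1(I)$ and a sequence tending to zero in $L^2(I)$. Hence it converges strongly in $L^2(I)$ for every $\theta$. Since the embedding $H^1(I')\subset C(I')$ is compact, it follows that
\begin{equation}\label{e:L2C}
h_k\to h\qquad\text{in }L^2(I;C(I')).
\end{equation}

\medskip
{\sc Step 2}. We claim that $h_k\to h$ locally uniformly in $\mathcal O$. It suffices to show that $h_k(t_k,\xi_k)\to h_0:=h(t_0,\xi_0)$ whenever $(t_k,\xi_k)\to(t_0,\xi_0)\in\mathcal O$, and we may pass to further subsequences.

Given $\sigma>0$, choose $d>0$ such that the square $|t-t_0|,|\xi-\xi_0|\le d$ lies in $\mathcal O$, and $|h-h_0|\le\sigma$ on it. By \eqref{e:L2C}, along a subsequence the convergence is uniform on almost every vertical segment of this square. Pick two such segments $t=t_1$ and $t=t_2$ with $t_1<t_0<t_2$ and $t_2-t_1\le\sigma d^2$. On the rectangle $[t_1,t_2]\times[\xi_0-d,\xi_0+d]$ consider
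$$\beta=2\sigma+\frac2{d^2}\Bigl((\xi-\xi_0)^2+4(t-t_1)\Bigr).$$
For large $k$ we have $|h_k-h_0|\le\beta$ on the boundary of the rectangle. Also, by \eqref{e:chart} and \eqref{e:coef},
$$\rho L\beta=\frac2{d^2}\Bigl(2|\we|^2+2(\xi-\xi_0)\sqrt\rho\,\om-4w_1\Bigr)<0 .$$
Since $Lh_k=0$, the maximum principle gives $|h_k-h_0|\le\beta$ in the whole rectangle. Hence $\limsup|h_k(t_k,\xi_k)-h_0|\le10\sigma$, and the claim follows.

\medskip
{\sc Step 3}. Fix $\zeta\in C_0^\infty((-3,3)^2)$ with $\zeta=1$ on $[-2,2]^2$, and put
$$g=(\partial_t-\partial_\xi^2)\bigl((1-\zeta)h\bigr).$$
This function is supported in $[-3,3]^2$. By the interior estimates for the heat equation, $|g|\le C$. We claim that
\begin{equation}\label{e:mom}
\iint g\,dt\,d\xi=\iint\xi\,g\,dt\,d\xi=0 .
\end{equation}
Take $\tilde\zeta\in C_0^\infty((-4,4)^2)$ equal to $1$ on $[-3,3]^2$, and let $\mathcal S=(-4,4)^2\setminus[-3,3]^2$. Let $\varphi$ be either $\tilde\zeta$ or $\xi\tilde\zeta$. Integration by parts, together with \eqref{e:chart} and \eqref{e:coef}, shows that
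$$-\iint g\varphi=\iint_{\mathcal S}h\,(\varphi_t+\varphi_{\xi\xi})=\lim_{k\to\infty}\frac{\sqrt\rho}\e\int_{\mathcal S}\om\,L^*\varphi\,dx\,dy .$$
On the other hand, $\int\om L^*\varphi=\int q\varphi$, where both integrals are over the whole plane.

If $\varphi=\tilde\zeta$, then $L^*\varphi=0$ on $[-3,3]^2$ and $\int q\varphi=\int q=0$. So the integral over $\mathcal S$ vanishes.

If $\varphi=\xi\tilde\zeta$, then $\varphi=\psi/\sqrt\rho$ and $L^*\varphi=\om/\sqrt\rho$ on $[-3,3]^2$. By \eqref{e:small} and \eqref{e:hyp},
$$\frac{\sqrt\rho}\e\Bigl|\int_{\mathcal S}\om L^*\varphi\Bigr|=\frac1\e\Bigl|\int q\psi-\int_{\{|t|,|\xi|\le3\}}\om^2\,dx\,dy\Bigr|\le\delta+\frac{C\e}{\sqrt\rho}\to0 .$$
This proves \eqref{e:mom}.

\medskip
{\sc Step 4}. Let $\mathcal E$ be the fundamental solution of $\partial_t-\partial_\xi^2$. The function $(1-\zeta)h-\mathcal E*g$ is a bounded solution of the heat equation on $\R^2$, so it is constant. We have $|\mathcal E_t|=|\mathcal E_{\xi\xi}|\le C(|t|+\xi^2)^{-3/2}$. By Taylor's formula and \eqref{e:mom}, $|\mathcal E*g|\le CK^{-3/2}$ on the boundary of the rectangle $[-K,K]\times[-\sqrt K,\sqrt K]$. Therefore the oscillation of $h$ on this boundary is at most $C_1K^{-3/2}$, with a universal $C_1$.

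Fix $K\ge100$ such that $C_1K^{-3/2}\le\frac1{2K}$. By Step 2, for large $k$,
$$\osc_{\partial Q_{K\rho}}\om\le\frac\e{K\rho}.$$
Now \eqref{e:sign} gives $|\om|\le\e/(K\rho)$ outside $Q_{K\rho}$, which contradicts the choice of the sequence.
\end{proof}

\begin{proofof}{Theorem \ref{t:prop}}
Replace $\we$ by the field from Lemma \ref{l:ext}. We may assume $\eta>0$, since otherwise $\we\equiv\eo$ by \eqref{e:ext}. Take $K$ and $\delta$ from Lemma \ref{l:step}, and put
$$\rho_n=K^n/\delta,\qquad\e=A\eta .$$
Here $A$ is a large universal constant, and $\eta_0$ is chosen small after $A$. We prove by induction that for every $n\ge0$
\begin{equation}\tag{H$_n$}\label{H}
|\we-\eo|\le\delta\ \text{ in }B_{\rho_n/\delta},\qquad|\om|\le\frac\e{\rho_j}\ \text{ outside }Q_{\rho_j}\quad(0\le j\le n).
\end{equation}
By \eqref{e:ext}, if $A$ is large and $\eta_0$ is small, then (H$_0$) holds and $|\om|\le\e/\rho_0$ in the whole plane.

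Assume \eqref{H}. Let $\om_0$ be the restriction of $\om$ to $Q_{\rho_0}$, and let $\om_j$ be its restriction to $Q_{\rho_j}\setminus Q_{\rho_{j-1}}$, both extended by zero. For $0\le j\le n+1$ we have $|\om_j|\le K\e/\rho_j$. Since $12\rho_{n+1}\le\rho_n/\delta$, the bound \eqref{e:area} applies to all these boxes. Hence, by Lemma \ref{l:BS},
\begin{equation}\label{e:pieces}
\|\om_j\|_{L^2}+\|\ke*\om_j\|_{L^\infty}\le C\e\,\rho_j^{-1/4}.
\end{equation}
The right-hand side is summable in $j$. Together with \eqref{e:q} this gives
$$\int_{Q_{\rho_n}}\om^2+\Bigl|\int q\psi\Bigr|\le C\e^2+C\eta=\bigl(CA\eta+C/A\bigr)\e\le\delta\e$$
for large $A$ and small $\eta_0$. Lemma \ref{l:step} now yields $|\om|\le\e/\rho_{n+1}$ outside $Q_{\rho_{n+1}}$.

Next, by Lemma \ref{l:tail} with $\rho=\rho_n$, the remainder $\om''=\om-\sum_{j\le n+1}\om_j$ satisfies $[\om'']\le C\e^{2/3}\rho_n^{-1/3}$. Lemma \ref{l:BS} then shows that, for all $z\in\R^2$,
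\begin{equation}\label{e:rep}
\Bigl|\we(z)-\eo-\sum_{j=0}^{n+1}\bigl((\ke*\om_j)(z)-(\ke*\om_j)(0)\bigr)\Bigr|\le C\e^{2/3}\Bigl(\frac{|z|}{\rho_n}\Bigr)^{1/3}.
\end{equation}
In $B_{\rho_{n+1}/\delta}$ we therefore have $|\we-\eo|\le C\e+C\e^{2/3}(K/\delta)^{1/3}$. This is at most $\delta$ if $\eta_0$ is small. None of the constants depends on $n$, so the induction is complete.

Letting $n\to\infty$ in \eqref{e:rep}, we obtain
$$\we=\we_\infty+\sum_{j=0}^\infty\ke*\om_j,\qquad\we_\infty:=\eo-\sum_{j=0}^\infty(\ke*\om_j)(0).$$
By \eqref{e:pieces} the series converges uniformly, and $|\we-\eo|\le C\eta$. Each term tends to zero at infinity, so $\we\to\we_\infty$. Finally, the isometry $\|\nabla(\ke*\om_j)\|_{L^2}=\|\om_j\|_{L^2}$ and \eqref{e:pieces} give $\|\nabla\we\|_{L^2(\R^2)}\le C\eta$. The modified field coincides with the original one outside $B_3$, and the theorem follows.
\end{proofof}

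\section{Classification of small solutions}\label{s:main}

\begin{proofof}{Theorem \ref{t:main}}
Let $\we\not\equiv\0$ and $\e_0<1$. Because of the boundary condition, the flux of $\we$ is zero. Consider the local Reynolds number
$$\mu(r)=r\sup_{\Omega_{r,4r}}|\we|,\qquad r\ge1 .$$
It is a continuous function of $r$, and $\mu(1)=\e$.

\medskip
{\sc Step 1}. The energy identity in $\Omega\cap B_{2r}$ reads
$$\int_{\Omega\cap B_{2r}}|\nabla\we|^2=\int_{S_{2r}}\bigl(\we\cdot\partial_\n\we-(\Phi-c)\,\we\cdot\n\bigr)\,ds ,$$
where $c$ is any constant. Applying Lemma \ref{l:int} to $r\we(r\,\cdot)$, we conclude that
\begin{equation}\label{e:en}
\mu(r)\le1\quad\Longrightarrow\quad\int_{\Omega\cap B_{2r}}|\nabla\we|^2\le Cr^{-2}.
\end{equation}
Since $\we\not\equiv\0$, the inequality $\mu(r)\le1$ cannot hold for all $r$. Let $r_*$ be the first radius with $\mu(r_*)=1$. Lemma \ref{l:ext} with $\ce=\0$ gives $\mu(r)\le C\e^{2/3}r^{4/3}$ for all $r\ge1$. Therefore
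\begin{equation}\label{e:rstar}
1/r_*\le C\sqrt\e .
\end{equation}

Put $\ve(z)=r_*\we(r_*z)$, extended by zero to the rescaled obstacle. This field solves \eqref{NS} for $|z|>1/r_*$, and $\sup_{\Omega_{1,4}}|\ve|=1$. By the choice of $r_*$, by Lemma \ref{l:ext} and by \eqref{e:en},
\begin{equation}\label{e:v}
|\ve(z)|\le\frac1{|z|}\ \ \Bigl(\frac1{r_*}\le|z|\le1\Bigr),\qquad|\ve(z)|\le C|z|^{1/3}\ \ (|z|\ge1),\qquad\int_{B_2}|\nabla\ve|^2\le C .
\end{equation}

\medskip
{\sc Step 2}. We claim that for every $\eta>0$ there is $R(\eta)$, independent of $\Omega$ and $\we$, such that
\begin{equation}\label{e:claim}
r_*\ge R(\eta)\quad\Longrightarrow\quad\sup_{\Omega_{1,4}}|\ve-\mathbf e|\le\eta\ \text{ for some unit vector }\mathbf e .
\end{equation}
Otherwise we have a sequence $\ve_k$ violating this conclusion, with $r_{*k}\to\infty$ and possibly different obstacles. By \eqref{e:v} and Lemma \ref{l:int}, a subsequence converges to a field $\mathbf u$, smoothly on compact subsets of $\R^2\setminus\{0\}$ and weakly in $H^1(B_2)$. The limit is divergence-free and solves \eqref{NS} away from the origin. Moreover, $\mathbf u=O(|z|^{1/3})$ at infinity and $\sup_{\Omega_{1,4}}|\mathbf u|=1$.

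The singularity at the origin is removable. Indeed, let $\theta\in C_0^\infty(\R^2)$, and let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The divergence-free fields
$$\nabla^\bot\Bigl(\chi\bigl(j^{-1}\ln\tfrac1{|z|}\bigr)\bigl(\theta(z)-\theta(0)\bigr)\Bigr)$$
have compact support in $\R^2\setminus\{0\}$, and they converge to $\nabla^\bot\theta$ in $H^1$ as $j\to\infty$. So $\mathbf u\in H^1_{\rm loc}(\R^2)$ is a weak solution to \eqref{NS} in the whole plane, and is therefore smooth.

Fix $r>0$ and apply \eqref{e:sign} to $\ve_k$ with $\Sigma=S_r$ and $k$ large. In the limit we find that the vorticity $\om_{\mathbf u}$ of $\mathbf u$ satisfies
$$\sup_{|z|\ge r}|\om_{\mathbf u}|\le\osc_{S_r}\om_{\mathbf u}.$$
The right-hand side tends to zero as $r\to0$, because $\om_{\mathbf u}$ is continuous at the origin. Hence $\om_{\mathbf u}\equiv0$. Then $\mathbf u$ is harmonic and grows sublinearly, so it is a constant vector, necessarily of length one. This contradiction proves \eqref{e:claim}.

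\medskip
{\sc Step 3}. Take $\eta_0$ and $C$ from Theorem \ref{t:prop}, and fix $\eta\le\eta_0$ with $C\eta\le\frac12$. By \eqref{e:rstar} we can choose a universal $\e_0$ so small that $r_*\ge R(\eta)$. After a rotation, \eqref{e:claim} allows us to apply Theorem \ref{t:prop} to $\ve$. Thus $\ve$ has a finite Dirichlet integral and converges uniformly to a vector $\ve_\infty$ with $\frac12\le|\ve_\infty|\le\frac32$. Returning to $\we$, we see that it is a $D$-solution with the limit $\we_\infty=\ve_\infty/r_*\ne\0$. The bound $|\we_\infty|\le C\sqrt\e$ follows from \eqref{e:rstar}.
\end{proofof}

\begin{proofof}{Corollary \ref{c:amick}}
The solution satisfies \eqref{G}, since it tends to zero. Choose $d=d(\Omega)>0$ so that every closed disk of radius $d$ centered in $\overline{\Omega_{1,4}}$ lies in $\Omega\cap B_5$. By the Poincar\'e and trace inequalities, the mean value of $\we$ over the boundary of such a disk is at most $C(\Omega)\sqrt{\e_1}$. The first estimate of Theorem \ref{t:basic}, with $r_1=0$, then gives $\sup_{\Omega_{1,4}}|\we|\le C(\Omega)\sqrt{\e_1}$. For small $\e_1$ Theorem \ref{t:main} applies. Its second alternative is excluded because $\we_\infty=\0$.
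\end{proofof}

\begin{rem}
If $\partial\Omega$ is connected, Theorem \ref{t:vort} gives $\sup_{\Omega_{1,4}}|\we|\le CV^{2/3}$. So the smallness assumption of Theorem \ref{t:main} can be replaced by a condition on the wall alone. In particular, in any counterexample to Conjecture \ref{conj} the total variation of the pressure along the wall is at least a universal constant divided by $(\operatorname{diam}U)^2$.
\end{rem}

\begin{rem}
For the system with viscosity $\nu$, rescaling turns the first estimate in \eqref{e:vort} into $[\om]_\Omega^3\le CV^2/\nu$, where $V$ is the total variation of the pressure along the wall. This is the order of magnitude of a Prandtl layer, where $|\om|\sim\nu^{-1/2}$ on an area $\sim\nu^{1/2}$. It follows that
$$\nu\int_E\om^2\le C\nu^{1/3}V^{4/3}|E|^{1/3}\qquad\text{for every measurable }E\subset\Omega .$$
Thus, as long as $V$ stays bounded, this local dissipation tends to zero with $\nu$.
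\end{rem}

\begin{thebibliography}{99}

\bibitem{A88} C.~J.~Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, \emph{Acta Math.} 161 (1988), 71--130.

\bibitem{AL87} M.~Avellaneda, F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

\bibitem{BFZ13} M.~Bildhauer, M.~Fuchs, G.~Zhang, Liouville-type theorems for steady flows of degenerate power law fluids in the plane, \emph{J. Math. Fluid Mech.} 15 (2013), 583--616.

\bibitem{FS67} R.~Finn, D.~R.~Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, \emph{Arch. Rational Mech. Anal.} 25 (1967), 26--39.

\bibitem{G11} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GW78} D.~Gilbarg, H.~F.~Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978), 381--404.

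\bibitem{GKR23} J.~Guillod, M.~Korobkov, X.~Ren, Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force, \emph{Comm. Math. Phys.} 397 (2023), 729--762.

\bibitem{KNSS09} G.~Koch, N.~Nadirashvili, G.~Seregin, V.~\v Sver\'ak, Liouville theorems for the Navier--Stokes equations and applications, \emph{Acta Math.} 203 (2009), 83--105.

\bibitem{KPR19} M.~Korobkov, K.~Pileckas, R.~Russo, On convergence of arbitrary $D$-solution of steady Navier--Stokes system in 2D exterior domains, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 385--407.

\bibitem{KPR20} M.~Korobkov, K.~Pileckas, R.~Russo, On the steady Navier--Stokes equations in 2D exterior domains, \emph{J. Differential Equations} 269 (2020), 1796--1828.

\bibitem{KR21} M.~Korobkov, X.~Ren, Uniqueness of plane stationary Navier--Stokes flow past an obstacle, \emph{Arch. Ration. Mech. Anal.} 240 (2021), 1487--1519.

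\bibitem{KR23} M.~Korobkov, X.~Ren, Stationary solutions to the Navier--Stokes system in an exterior plane domain: 90 years of search, mysteries and insights, \emph{J. Math. Fluid Mech.} 25 (2023).

\bibitem{KR25} M.~Korobkov, X.~Ren, On basic velocity estimates for the plane steady-state Navier--Stokes system and its applications, arXiv:2405.17884.

\bibitem{KZ26} M.~Korobkov, Z.~Zhuang, Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity, arXiv:2609.30844.

\bibitem{L33} J.~Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J. Math. Pures Appl.} 12 (1933), 1--82.

\bibitem{Yud03} V.~I.~Yudovich, Eleven great problems of mathematical hydrodynamics, \emph{Mosc. Math. J.} 3 (2003), 711--737.

\end{thebibliography}
\end{document}
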